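\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{definition}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}

\def\p{\partial}
\def\na{\nabla}
\def\les{\lesssim}
\def\eps{\varepsilon}
\def\Om{\Omega}
\def\om{\omega}
\def\vr{\varrho}
\def\ka{\kappa}
\def\Rr{\mathbb{R}}
\def\Zz{\mathbb{Z}}
\def\Tt{\mathbb{T}}
\def\cA{\mathcal{A}}
\def\cD{\mathcal{D}}
\def\cI{\mathcal{I}}
\def\cO{\mathcal{O}}
\def\cR{\mathcal{R}}

\title{On the failure of magnetic relaxation for 2D viscous non-resistive MHD}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Abstract}
Moffatt's relaxation conjecture predicts that the magnetic field in a viscous, perfectly conducting fluid converges to an equilibrium as time tends to infinity. We disprove it in two dimensions, both for the viscous non-resistive MHD equations and for the relaxation equation with the Stokes law. We construct global $C^\infty$ solutions on the torus, with arbitrarily small data, in which the distance between two magnetic rings oscillates forever. The field has no limit, even weakly and up to translations. The main tool is an asymptotic stability theorem for compactly supported rings, with constants that are uniform over a class of profiles whose field lines have unbounded periods.

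\tableofcontents

\section{Introduction}
A viscous, incompressible and perfectly conducting fluid on a flat torus obeys
\begin{equation}\label{MHD}
\begin{aligned}
\p_tB+u\cdot\na B&=B\cdot\na u,\\
\iota(\p_tu+u\cdot\na u)-\nu\Delta u+\na p&=B\cdot\na B,\\
\operatorname{div}u=\operatorname{div}B&=0,\qquad \textstyle\int u\,dx=0,
\end{aligned}
\end{equation}
with $\nu>0$ and $\iota=1$. The case $\iota=0$ is the magnetic relaxation equation (MRE) with the Stokes law. The condition on the mean of $u$ excludes a Galilean drift.

\begin{lemm}[Energy identity]\label{lem:energy}
Smooth solutions of \eqref{MHD} satisfy
\[
\frac12\frac{d}{dt}\big(\iota\|u\|_{L^2}^2+\|B\|_{L^2}^2\big)=-\nu\|\na u\|_{L^2}^2 .
\]
\end{lemm}
\begin{proof}
Pair the first equation with $B$ and the second with $u$. The transport and pressure terms integrate to zero, and the right-hand sides add up to $\int B\cdot\na(u\cdot B)=0$.
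\end{proof}

Energy is thus lost as long as the fluid moves, while the first equation preserves the topology of the field lines. On these grounds Arnold \cite{Arn} and Moffatt \cite{Mof85,Mof21} proposed that the fluid comes to rest and that $B(t)$ converges to an equilibrium, that is, to a solution of the steady Euler equations $B\cdot\na B=\na p$. This is the \emph{magnetic relaxation conjecture}.

Let us recall what is known. For the MRE with the Darcy law, in which $-\nu\Delta u$ is replaced by $u$, Brenier \cite{Bre} constructed global dissipative solutions in 2D. For the law $(-\Delta)^\sigma u$ with $\sigma>1+d/2$, Beekie, Friedlander and Vicol \cite{BFV} proved global regularity and $u(t)\to0$, and left the convergence of $B(t)$ open; see \cite[Remark 4.2]{BFV} and Tan \cite{Tan}. Convergence has been proved near particular equilibria. For the Darcy law these include a constant field \cite{BFV}, and the non-vanishing shears and 2.5D states of Mohammadkhani and Nguyen \cite{MN}. For \eqref{MHD} with $\iota=1$ they include constant fields \cite{LXZ,RWXZ} and the sheared fields of Cai, Han and Zhao \cite{CHZ}. Ciampa and Luc\`a \cite{CL} approach relaxation by a stable manifold method, and Constantin and Pasqualotto \cite{CP} obtain equilibria as long-time limits of a Voigt regularization. In the negative direction, gradients can grow without bound in 3D \cite{BFV}, and Enciso and Peralta-Salas \cite{EP} found obstructions to relaxation towards smooth 3D equilibria of the same topology. Neither result excludes convergence in a weak topology, and we know of no earlier planar solution that fails to converge.

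We show that the conjecture is false in the plane. By scaling we may take $\Tt^2=(\Rr/20\Zz)^2$. For a smooth function $\Om$ supported in $[2,3]$ and $c\in(4,6)$, the field
\[
B_{\Om,c}(x)=\sum_\pm\Om\big(\tfrac12|x\mp ce_1|^2\big)\,(x\mp ce_1)^\perp
\]
consists of two disjoint circular rings centered at $\pm ce_1$. It is an equilibrium.

\begin{theo}\label{thm:main}
Let $\nu>0$ and $\iota\in\{0,1\}$. There are a $C^\infty$ solution $(u,B)$ of \eqref{MHD} on $\Tt^2\times[0,\infty)$, a smooth $\Om_*\not\equiv0$ supported in $[2,3]$, a number $r>0$ and a continuous function $c:[0,\infty)\to(4,6)$ such that
\[
\lim_{t\to\infty}\Big(\|u(t)\|_{H^1}+\|B(t)-B_{\Om_*,c(t)}\|_{L^\infty}\Big)=0,\qquad
\liminf_{t\to\infty}c(t)=5-r,\quad\limsup_{t\to\infty}c(t)=5+r .
\]
In particular, $B(t)$ has no limit in the sense of distributions, even after time-dependent translations. One can take $B(0)$ arbitrarily small in any given Sobolev norm, and $u(0)=0$ when $\iota=1$.
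\end{theo}

\begin{rema}
All limit points of this solution are smooth equilibria, so the theorem does not contradict the weaker assertion of convergence along subsequences. The proof uses viscosity and does not cover the Darcy law.
\end{rema}

Our starting point is the geometric observation of \cite[Section 3]{MN}. Along a closed field line, relaxation acts as a diffusion in the flow parameter. It removes the oscillating part at a rate set by the period of the line, so the rate degenerates when the periods are unbounded. In \cite{MN} this is applied to a linear equation for the third component of a 2.5D field. We apply it to the shapes of the field lines themselves, and we use long periods to postpone motion.

Surround a ring by a thin layer of very weak field whose lines are unevenly spaced. The layer is negligible in $C^\infty$ and does nothing for a long time. Eventually its lines even out, which makes the fluid slip along the edge of the ring, and the slip displaces the ring. The displacement does not tend to zero with the strength of the layer. A layer of thickness $H$ can produce a displacement much larger than $H$. Hence infinitely many layers of finite total thickness can keep the ring moving forever.

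Propulsion by surface slip goes back to Lighthill \cite{Lig}, and we compute it by the reciprocal theorem, as in Stone and Samuel \cite{SS}. Non-convergent solutions of other gradient systems appear in \cite{PR} and, through an infinite sequence of ever slower events, in \cite{PP}.

The main difficulty is that global regularity for \eqref{MHD} cannot be taken for granted, and that the damping vanishes to infinite order at the edge of a ring. Section \ref{sec:rings} proves a stability theorem that allows for this. Section \ref{sec:fail} contains the construction.

\section{Stability of magnetic rings}\label{sec:rings}
If $(u,B)$ solves \eqref{MHD} with $\nu=1$ and some $\iota\ge0$, then $(\lambda u,\sqrt{\nu\lambda}B)(x,\lambda t)$ solves it with viscosity $\nu$ and inertia $\nu\iota/\lambda$. We therefore set $\nu=1$ and fix $\iota\in[0,\iota_0]$, where $\iota_0$ is a small absolute constant. Constants may depend on $\iota$ unless we say otherwise.

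Write $u=\na^\perp\psi=(-\p_2\psi,\p_1\psi)$ and $\om=\Delta\psi$. We consider only \emph{symmetric} solutions, for which $\psi$ is odd in each variable and the stream function of $B$ is even in each variable. This class is preserved by \eqref{MHD}. Spatial integrals are taken over the half torus $\cD=\{0<x_1<10\}$, which contains one ring, and test functions are odd in $x_1$.

\begin{defi}\label{def:profile}
Let $\gamma=10^{-3}$, and $m(x)=\min(x,1/x)$ with $m(0)=0$. A \emph{profile} is a smooth function $\Om:\Rr\to[0,2)$ such that
\begin{itemize}
\item[(i)] $\{\Om>0\}=(2,b)$ for some $b\in[\frac52,3]$, and $\Om\ge1$ on $[2.2,2.3]$;
\item[(ii)] $\Om$ is nondecreasing for $s\le\frac94$ and nonincreasing for $s\ge\frac94$;
\item[(iii)] $\Lambda_\Om(1)<\infty$, where
\[
g_\Om(t)=\int m\big(t\Om(s)^2\big)\,ds,\qquad \Lambda_\Om(t_0)=\int_{t_0}^\infty g_\Om(t)^\gamma\,\frac{dt}t .
\]
\end{itemize}
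\end{defi}
The field line with label $s$ will have period $2\pi/\Om(s)$. Thus $g=g_\Om$ measures the set of lines whose period is comparable to $\sqrt t$. Since $g(t')\ge g(t)/2$ for $t\le t'\le2t$, we have
\begin{equation}\label{g}
\frac1{40t}\le g(t),\qquad g(t)^\gamma\les\Lambda_\Om(t_0)\qquad(t\ge t_0\ge1).
\end{equation}

Around $ce_1$ we use the coordinates $x=ce_1+\sqrt{2a}(\cos\theta,\sin\theta)$, so that $dx=d\theta\,da$. \emph{The annulus} is the set $a\in I:=(\frac12,\frac92)$.

\begin{defi}
A \emph{chart} is a pair $(c,\eta)$, where $|c-5|<1$ and $\eta(\theta,s)$ is smooth, $C^1$-small, even in $\theta$, compactly supported in $s\in I$, and satisfies
\begin{equation}\label{gauge}
\int\eta(\theta,s)\,d\theta=0\quad\text{for all }s,\qquad\int\eta(\theta,\tfrac94)e^{i\theta}d\theta=0 .
\end{equation}
The relation $a=A(\theta,s):=s+\eta(\theta,s)$ defines a label $s(x)$ on the annulus. We say that $(\Om,c,\eta)$ \emph{represents} $B$ if $B=\Om(s)\na^\perp s$ on the annulus and $B=0$ elsewhere in $\cD$.
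\end{defi}

We write $T=\p_\theta$ at fixed $s$, which is the derivative along the field lines. A chart given at one time is continued as follows. Transport the curve $\{s=\frac94\}$ by $u$, and define $c(t)$ by the ODE
\begin{equation}\label{c}
\int_{\{s=9/4\}}\tilde\psi\sin\theta\,d\theta=0,\qquad\tilde\psi:=\psi+\dot c\,x_2 .
\end{equation}
Fix $\chi\in C_c^\infty(\frac34,\frac{17}4)$ equal to $1$ on $[1,4]$, and let $\phi=\chi(a)\tilde\psi$. In the frame moving with $ce_1$, transport the labels by $\na^\perp\phi$. On the ring this is the velocity of the fluid, so $(\Om,c(t),\eta(t))$ represents $B(t)$. Labels move with angular velocity $\p_a\phi$ and with $a$-velocity $-\p_\theta\phi|_a$. Hence
\begin{equation}\label{eta}
\dot\eta=-T\phi ,
\end{equation}
and \eqref{gauge} persists.

The chart extends to all of $\cD$. Fix a symmetric divergence-free field in $C_c^\infty(\cD)$ that equals $e_1$ for $|x-5e_1|\le4$. Let $\Xi$ be the map $(\theta,s)\mapsto(\theta,A)$ around $5e_1$, extended by the identity and followed by the flow of this field for time $c-5$. Its Jacobian $j$ equals $A_s$ on the annulus and $1$ elsewhere. We identify functions with their pullbacks by $\Xi$, and a dot is the time derivative of the pullback. The symbols $\na_x$ and $\Delta$ refer to the physical variable, while $\na$ and $\Delta_0$ refer to the reference variable. We put $\vr=j\om$.

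For $f(\theta,s)$ let $Jf=(f,Tf,f_s)$, let $J^2f$ list the derivatives of order at most $2$, and set
\[
[f]_k(s)=\|f(\cdot,s)\|_{H^k_\theta},\qquad\|f\|_k=\|[f]_k\|_{L^2(I)},\qquad|f|_k=\|[f]_k\|_{L^\infty(I)} .
\]
A norm without subscript is that of $L^2(\cD)$. Fix a cutoff $\zeta(s)\in C_c^\infty(\frac54,\frac{15}4)$ equal to $1$ on $[\frac32,\frac72]$. Define
\begin{gather*}
Y=J\eta,\qquad N_k=\|J^2\eta\|_k,\qquad M_k=\|\Om Y\|_k,\qquad U_k=\|J^2\phi\|_k,\qquad D=\|\om\|^2,\\
Q_k^2=U_k^2+D+t^{-1}M_{k+1}^2+t\|\Om\dot Y\|_0^2+t\|\dot\vr\|^2+t^{1/10}\|\zeta\dot\vr\|_{k-1}^2 .
\end{gather*}

\begin{theo}\label{thm:stab}
There are $\delta_*,C_*>0$, independent of the profile, with the following property. Let $t_0\ge2$, $\Lambda:=\Lambda_\Om(t_0)\le\delta_*$ and $0<\delta\le\delta_*$. Let $(u,B)$ be a smooth symmetric solution on $[0,t_0]$, with $B(t_0)$ represented by $(\Om,c,\eta)$. Assume that $|c(t_0)-5|\le\delta_*$ and
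\begin{equation}\label{hyp}
N_4(t_0)+t_0Q_4(t_0)\le\delta,\qquad\sup_{[t_0-1,t_0]}\big(t_0\|\om\|+\|u\|_{L^\infty}\big)\le\delta .
\end{equation}
Then the solution and the chart are global and smooth, and
\begin{equation}\label{concl}
\sup_{t\ge t_0}\big(\|Y\|_{L^\infty}+N_4+t\|\om\|+t^{1/2}\|u\|_{L^\infty}\big)+\Big(\int_{t_0}^\infty tQ_4^2\,dt\Big)^{1/2}+\int_{t_0}^\infty|\dot c|\,dt\le C_*\delta .
\end{equation}
Moreover $c(t)\to c_\infty$ and $\|J^2(\eta(t)-\eta_\infty)\|_4\to0$, where $\eta_\infty=0$ for $2\le s\le b$. In particular $B(t)\to B_{\Om,c_\infty}$ uniformly.
\end{theo}

The proof occupies the rest of this section. Energy estimates give a velocity of size $1/t$, which is not integrable. We gain the missing factor $g^\gamma$ as follows. Field lines of short period have already relaxed, and those of long period exert almost no force.

\subsection{Local well-posedness}
For $l\ge3$, the usual commutator and product estimates give
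\[
\frac d{dt}\big(\iota\|u\|_{H^l}^2+\|B\|_{H^l}^2\big)+\|\na_xu\|_{H^l}^2\les\big(\|\na_xu\|_{L^\infty}+\|B\|_{L^\infty}^2\big)\big(\iota\|u\|_{H^l}^2+\|B\|_{H^l}^2\big).
\]
We use the standard consequences of the energy method, as in \cite[Chapter 3]{MB}. Smooth data generate a unique smooth solution. It depends continuously on the data in $C^\infty$ on compact subintervals of its lifespan. It continues as long as $\int(\|\na_xu\|_{L^\infty}+\|B\|_{L^\infty}^2)\,dt$ is finite.

\subsection{Evolution equations for $\eta$ and $\phi$}
In this subsection $N_4$ and $|c-5|$ are small, and constants do not depend on $\iota$. We freely use the one-dimensional inequalities
\begin{equation}\label{calc}
[fh]_k\les[f]_1[h]_k+[f]_k[h]_1,\qquad|f|_k^2\les\|f\|_k\|Jf\|_k ,
\end{equation}
Moser's estimate for smooth functions of $(s,Y)$, and Poincar\'e's inequality in $\theta$. The last applies to $\eta$ by \eqref{gauge}, and to $\phi$ and $\vr$ because they are odd.

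The magnetic energy is
\[
E(\eta)=\frac12\|B\|^2=\iint\Om^2F(s,Y)\,d\theta\,ds,\qquad F=\frac1{A_s}\Big(A+\frac{(T\eta)^2}{4A}\Big).
\]
We write $E'$ and $E''$ for its differentials at $\eta$.

\begin{lemm}[Coercivity]\label{lem:coer}
If $v$ satisfies \eqref{gauge}, then $E''[v,v]\approx\|\Om Jv\|_0^2$. Moreover $E(\eta)-E(0)\approx M_0^2$.
\end{lemm}
\begin{proof}
At $\eta=0$ we have $E'[v]=0$. With $v=\sqrt s\,z$ we also have
\[
\tfrac12E''[v,v]=\iint\Om^2\Big(s^2z_s^2+\frac{(Tz)^2-z^2}4\Big).
\]
This controls $\Om z_s$, and all Fourier modes $|n|\ge2$ of $\Om z$ and $\Om Tz$. The mode $0$ vanishes, and the modes $z_{\pm1}$ vanish at $s=\frac94$. Monotonicity of $\Om$ gives $\Om(s)|z_{\pm1}(s)|\le\int\Om|z_{\pm1}'|$. The general case follows since $Y$ is small in $L^\infty$.
\end{proof}

A flow with stream function $\Phi$ changes $\eta$ at the rate $-T\Phi$. Hence $\int(B\cdot\na_xB)\cdot\na_x^\perp\Phi\,dx=E'[T\Phi]$, and in particular $E'[Tx_2]=0$. Put $\cA(f,h)=\int\Delta f\Delta h\,dx$, and let $\cA_0$ be the corresponding form for $\Delta_0$. The vorticity equation becomes
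\begin{equation}\label{global}
\cA(\psi,\Phi)=E'[T\Phi]+\iota\cI(\Phi),\qquad\cI(\Phi)=\int(\p_t\om+u\cdot\na_x\om)\Phi\,dx=\int(\dot\vr\,\Phi-\om\,\mathbf w\cdot\na\Phi).
\end{equation}
Integrals without $dx$ are in the reference variable. The field $\mathbf w$ is $j$ times the velocity of the fluid relative to the chart. On the annulus its $(\theta,s)$ components are $(\tilde\psi_s,T(\phi-\tilde\psi))$. Elsewhere it is linear in $(\na\psi,\dot c)$, with coefficients that are smooth in $c$ and in space. For $\Phi$ supported in the annulus we also have
\begin{equation}\label{local}
\cA(\phi,\Phi)=E'[T\Phi]+\iint S\Phi,\qquad
S=\begin{cases}\iota\big(\dot\vr+T(\om\phi_s)\big)&\text{on }\operatorname{supp}\zeta,\\ A_s\Delta^2\phi&\text{for }s\notin[2,3].\end{cases}
\end{equation}

Let $\Delta'[v]$ and $\cA'[v]$ denote derivatives with respect to $\eta$ in the direction $v$. Let $|f|_*=|\na_xf|+|\na_x^2f|$. In part (i) below, $O(1)$ is a smooth function of $(s,Y)$, and $O(Y)$ is one that vanishes at $Y=0$.

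\begin{lemm}[The viscous form]\label{lem:visc}
Let $k\in\{4,5\}$.

(i) On the annulus, $(\Delta-\Delta_0)f=O(Y)J^2f+O(1)\na^2\eta\,f_s$. Hence, for functions supported there,
\[
(\cA-\cA_0)(f,h)=\iint(R_2\cdot J^2h+R_1h_s),
\]
where $R_2$ has the same form as $(\Delta-\Delta_0)f$ and $R_1=O(1)\na^2\eta\,\Delta f$. For such functions $\|\Delta f\|_l\approx\|J^2f\|_l$ when $0\le l\le4$.

(ii) We have $U_k^2\les\cA(\phi,(-T^2)^k\phi)+CN_k^2U_1^2$. Let $0<d<1$ and $0\le\xi(s)\le1$, with $|\xi'|^2+|\xi''|\les d^{-2}$. Then $Z_k=\|\xi^2J^2\phi\|_k+d^{-2}|J\phi|_k$ satisfies
\[
Z_k^2\les\cA(\phi,\xi^4(-T^2)^k\phi)+Cd^{-4}|J\phi|_k^2+CN_k^2Z_1^2 .
\]

(iii) We have $\Delta'[v]f=-\Delta v\,\p_af+O(|Jv||f|_*)$ and
\[
\cA'[v](f,h)=-\iint\Delta v\,(f_s\Delta h+h_s\Delta f)+O\Big(\iint|Jv||f|_*|h|_*\Big).
\]
\end{lemm}
\begin{proof}
(i) In the variables $(\theta,s)$ we have $A_s\Delta f=\p_\alpha(G^{\alpha\beta}\p_\beta f)$, where
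\begin{equation}\label{G}
G^{\theta\theta}=\frac{A_s}{2A},\qquad G^{\theta s}=-\frac{T\eta}{2A},\qquad G^{ss}=\frac1{A_s}\Big(2A+\frac{(T\eta)^2}{2A}\Big).
\end{equation}
This gives the formulas. Put second derivatives in $L^2_s$ and first derivatives in $L^\infty_s$. Then \eqref{calc} yields $\|(\Delta-\Delta_0)f\|_l\les N_4\|J^2f\|_l$. The elliptic estimate for $\Delta_0$, which commutes with $T$, finishes (i).

(ii) Move $T^k$ onto $\phi$. Commuting $\xi$ with $\Delta_0$ and applying the elliptic estimate to $\xi^2T^k\phi$ shows that $\cA_0(\phi,\xi^4(-T^2)^k\phi)\ge C^{-1}Z_k^2-Cd^{-4}|J\phi|_k^2$. Every term in $J^2(\xi^4T^k\phi)$ contains the factor $\xi^2$. So (i) and \eqref{calc} bound the contribution of $\cA-\cA_0$ by $C(N_1Z_k+N_kZ_1)Z_k$. For $\xi=1$ there are no commutators, which gives the first assertion.

(iii) The variation moves points by the vector field $\mathbf v=v\,\p_a$. Therefore $\Delta'[v]f=-\Delta\mathbf v\cdot\na_xf-2\na_x\mathbf v:\na_x^2f$, and $dx$ varies by $\operatorname{div}\mathbf v\,dx$. The field $\p_a$ is smooth on the annulus, and $\p_af\,dx=f_s\,d\theta\,ds$.
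\end{proof}

Let $V=U_2+D^{1/2}$. The trace theorem and \eqref{c} give $|\dot c|\les\|u\|$. By this bound, \eqref{eta} and Lemma \ref{lem:visc}(iii), the time derivative of the operator $\Delta$ satisfies $\|\dot\Delta f\|\les V\|f\|_{H^2}$. Differentiating $j\Delta\psi=\vr$ and \eqref{c}, we obtain
\begin{equation}\label{dots}
\|\mathbf w\|_{L^6}\les D^{1/2},\qquad\|\dot\psi\|_{H^2}+\|\dot\om\|+|\ddot c|+\|\dot{\mathbf w}\|_{L^6}\les\|\dot\vr\|+VD^{1/2},
\end{equation}
and consequently
\begin{equation}\label{I}
|\cI(\Phi)|\les(\|\dot\vr\|+D)\|\Phi\|_{H^2}.
\end{equation}

\subsection{Integrable estimates for the velocity}
Assume the hypotheses of Theorem \ref{thm:stab}. From now on $k,l\in\{4,5\}$. On an interval $[t_0,t_1]$ where the solution and the chart exist, set
\[
K_k^2=\delta^2+\sup_{[t_0,t_1]}\big(N_k^2+tM_k^2+tU_3^2+t^2D\big)+\int_{t_0}^{t_1}tQ_k^2\,dt .
\]
Our bootstrap assumption is
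\begin{equation}\label{boot}
K_4\le\delta^{1/2},\qquad|c-5|\le2\delta_* .
\end{equation}
No smallness of $K_5$ is assumed. Let $q=Q_4/K_4+Q_5/K_5+1/t$ and $\ka=g^\gamma q$. Then $Q_k\le K_kq$. By \eqref{g} and the Cauchy--Schwarz inequality,
\begin{equation}\label{kappa}
\int\ka\,dt+\Big(\int t\ka^2dt\Big)^{1/2}\les\Lambda,\qquad t^{-\gamma}\les g^\gamma\les\Lambda .
\end{equation}

\begin{lemm}[The field-free region]\label{lem:free}
Let $\cO\subset\cD$ have distance at least $d_0$ from $\operatorname{supp}B(\tau)$ for all $\tau\in[t-1,t]$. Let $\p_t\tilde\psi$ be taken at fixed $x-ce_1$. Then, with constants depending on $n$ and $d_0$,
\[
\|\tilde\psi\|_{C^n(\cO)}\les(K_4\|u\|/t)^{1/2}\les K_4/t,\qquad\|\p_t\tilde\psi\|_{C^n(\cO)}\les t^{1/4}\|\dot\vr\|+K_4t^{-5/4}.
\]
\end{lemm}
\begin{proof}
Let $\iota>0$. Near $\cO$ we have $\iota(\p_t\om+u\cdot\na_x\om)=\Delta\om$, and $\|u\|_{H^1}\les K_4/t\le1$ on $[t-1,t]$. Interior regularity for the vorticity equation \cite{Ser} bounds every spatial derivative of $\om$ on a smaller neighborhood by $C\sup_{[t-1,t]}\|\om\|\les K_4/t$. The same bound for $\p_t\om$ follows from the equation.

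In $L^2$ we have $\|\tilde\psi\|\les\|u\|$, and \eqref{dots} gives $\|\p_t\tilde\psi\|\les P:=\|\dot\vr\|+K_4t^{-3/2}$. Interior elliptic estimates then bound all derivatives of $\tilde\psi$ by $CK_4/t$, and those of $\p_t\tilde\psi$ by $C(P+K_4/t)$. Interpolating with the $L^2$ bounds gives $(K_4\|u\|/t)^{1/2}$ and $P^{1/2}(P+K_4/t)^{1/2}$. Young's inequality finishes the proof. If $\iota=0$, both functions are biharmonic near $\cO$, and the $L^2$ bounds suffice.
\end{proof}

By \eqref{hyp} and \eqref{boot}, the lemma applies with a fixed $d_0$ outside the set $\{\frac32\le s\le\frac72\}$.

\begin{lemm}[Gain of integrability]\label{lem:gain}
We have
\begin{gather}
\|u\|\les g^{1/16}Q_4,\qquad|J\phi|_k\les g^{1/192}Q_k,\qquad\|S\|_{k-1}\les K_k\ka,\label{gain1}\\
\big\|[Y]_k[J^2\phi]_l\big\|_{L^2(I)}\les K_kK_l\,\ka .\label{gain2}
\end{gather}
In \eqref{gain2} one may replace $Y(t)$ by $Y(t')$ for any $t'\in[t,t_1]$.
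\end{lemm}
\begin{proof}
\emph{Step 1: the relaxed lines.} The sets $\Sigma=\{t\Om^2\ge g^{-1/2}\}\subset\Sigma'=\{t\Om^2\ge g^{1/2}\}$ are intervals. They contain $[2.2,2.3]$, by \eqref{g} and because $t_0$ is large. Chebyshev's inequality gives $|\Sigma'\setminus\Sigma|\le g^{1/2}$.

Suppose that $t^{1/2}\|\Om f\|_n+\|Jf\|_n\le X$. Then $\|[f]_n\|_{L^2(\Sigma)}\le g^{1/4}X$. By \eqref{calc} on $\Sigma$ and H\"older continuity in $s$,
\begin{equation}\label{near}
[f]_n(s)\les\big(g^{1/8}+\operatorname{dist}(s,\Sigma')^{1/2}\big)X .
\end{equation}
By \eqref{eta}, this applies to $f=J\phi$ with $n=0$ and $X=CQ_4$. Interpolating with $|J\phi|_4\les Q_4$, we get $[J\phi]_2\les g^{1/16}Q_4$ on $\Sigma'$.

\emph{Step 2: proof of \eqref{gain1}.} Let $\phi^\flat=\phi$ on $\Sigma'$. On each side of $\Sigma'$, continue $\phi^\flat$ by its first-order Taylor polynomial in $s$, multiplied by $\zeta$. Then $\phi^\flat\in H^2$. By Step 1, the norms of $J\phi^\flat$ in $L^2$ and of $\Delta\phi^\flat$ in $L^2(\{s\notin\Sigma'\})$ are $O(g^{1/16}Q_4)$.

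The function $\psi^\sharp=\psi-\phi^\flat$ equals $-\dot cx_2$ on $\Sigma'$, so $\Delta\psi^\sharp=0$ there. By \eqref{global} and $E'[Tx_2]=0$,
\[
\|\Delta\psi^\sharp\|^2=E'[T(\phi-\phi^\flat)]+\iota\cI(\psi^\sharp)-\int_{s\notin\Sigma'}\Delta\phi^\flat\Delta\psi^\sharp\,dx .
\]
On the support of $\phi-\phi^\flat$ we have $\Om\le g^{1/4}t^{-1/2}$. So the first term is $O(g^{1/4}t^{-1/2}M_0Q_4)=O(g^{1/4}Q_4^2)$. By \eqref{I}, the second is $O(t^{-1/2}Q_4\|\Delta\psi^\sharp\|)$. Hence $\|\Delta\psi^\sharp\|\les g^{1/16}Q_4$, which proves the bound for $\|u\|$.

It follows that $\|J\phi\|_0\les g^{1/16}Q_4$. Since $\|J\phi\|_{k+1}\les U_k$, interpolation gives $\|J\phi\|_k\les g^{1/96}Q_k$. The bound for $|J\phi|_k$ now follows from \eqref{calc}. Finally, \eqref{local} and Lemma \ref{lem:free} give
\[
\|S\|_{k-1}\les t^{-1/20}Q_k+U_1(U_k+N_kU_1)+(K_4\|u\|/t)^{1/2}\les K_k\ka .
\]

\emph{Step 3: proof of \eqref{gain2}.} Let $d=g^{2\gamma}$. Choose $\xi$ as in Lemma \ref{lem:visc}(ii), with $\xi=0$ on $\Sigma'$ and $\xi=1$ where $\operatorname{dist}(s,\Sigma')\ge d$. For $\Phi=\xi^4(-T^2)^k\phi$, the right-hand side of \eqref{local} is at most $C(g^{1/4}t^{-1/2}M_k+\|S\|_{k-1})Z_k$. Also $d^{-2}g^{1/192}\le g^\gamma$. Thus $Z_k\les K_k\ka+N_kZ_1$. Taking first $k=4$ and then $k=5$, we find $Z_k\les K_k\ka$.

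Where $\xi=1$, we combine this with $|Y|_k\les K_k$. Elsewhere $[Y]_k\les g^\gamma K_k$ by \eqref{near}, and we use $U_l\le K_lq$. We have used only that $t^{1/2}\|\Om Y\|_k+\|JY\|_k\les K_k$, which also holds for $Y(t')$.
\end{proof}

\begin{lemm}[Pointwise estimate]\label{lem:point}
On the annulus, $|\phi|_*\les\Om(s)M_3+K_4\ka$.
\end{lemm}
\begin{proof}
We have $|\na_x\phi|+|T\na_x\phi|\les|J\phi|_2\les K_4\ka$. A symmetric $2\times2$ matrix is determined by its trace and its action on one nonzero vector. So it suffices to estimate $h=\Delta\phi$, which we extend by zero beyond $I$.

Let $F_0,F_1,F_2$ be the partial derivatives of $F$ in $\eta,T\eta,\eta_s$. By \eqref{local},
\[
\p_\alpha(G^{\alpha\beta}\p_\beta h)=\Om^2(T^2F_1-TF_0)+\p_s(\Om^2TF_2)+S .
\]
Hence $P=G^{ss}h_s+G^{\theta s}Th+T(G^{\theta s}h)-\Om^2TF_2$ satisfies
\[
P_s=T\big(h\,\p_sG^{\theta s}-G^{\theta\theta}Th\big)+\Om^2(T^2F_1-TF_0)+S .
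\]
By \eqref{G}, $\eta_{ss}$ does not occur in the coefficients on the right. Thus $|P_s|\les[h]_3+\Om^2[Y]_3+[S]_1$.

Let $s\ge\frac94$, and integrate from the right end of $I$, where $P=0$. Since $\Om$ is nonincreasing there, $|P|\les K_4q+\Om(s)M_3$. With $d=g^{2\gamma}$, a second integration gives
\[
|h(\theta,s')-h(\theta,s)|\les d^{1/2}K_4q+\Om(s)M_3\qquad(s\le s'\le s+d).
\]
The divergence form of $A_sh$ gives $|\int_s^{s+d}A_sh\,ds'|\les|J\phi|_2$. Therefore
\[
|h|\les\Om M_3+d^{1/2}K_4q+d^{-1}|J\phi|_2\les\Om M_3+K_4\ka .
\]
For $s\le\frac94$, integrate from the left.
\end{proof}

\subsection{Proof of Theorem \ref{thm:stab}}
We bound each part of $K_k^2$ by a constant times
\[
\cR_k=\delta^2+N_k(t_0)^2+t_0^2Q_k(t_0)^2+(K_4+\Lambda)K_k^2 .
\]

\subsubsection{The shape of the field lines}
Let $w=T^k\eta$, and take $\Phi=(-T)^{k+1}w$ in \eqref{local}. Lemma \ref{lem:coer} and Moser's estimate give
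\[
E'[T\Phi]=\iint\Om^2\,T^{k+1}(F_Y)\cdot T^{k+1}Y\ge C^{-1}M_{k+1}^2 .
\]
The coefficients of $\cA$ depend on $\theta$ only through $\eta$. Integrating by parts and using \eqref{eta}, we get
\[
\cA(\phi,\Phi)=-\cA(\dot w,w)+\cA'[Tw](\phi,w)+R .
\]
Here $R$ collects the terms of the Leibniz and chain rules in which no occurrence of $\eta$ or $\phi$ receives all $k+1$ derivatives. Thus
\begin{equation}\label{first}
\frac12\frac d{dt}\cA(w,w)+C^{-1}M_{k+1}^2\le\frac12\cA'[\dot\eta](w,w)+\cA'[Tw](\phi,w)+R+C\|S\|_{k-1}N_k .
\end{equation}
Lemma \ref{lem:visc}(iii), \eqref{gain1} and \eqref{gain2} bound the first term on the right by $CK_4K_k^2\ka$.

The same bound holds for $R$. Each term of $R$ has one factor from $w$, one from $\phi$, and at least one from $\eta$. At most two factors are second derivatives before $T$ is applied. Since $k+1\le6$, at most one factor receives more than three of the derivatives $T$. We put the most differentiated factor and the $w$-factor in $L^2_\theta$, and the others in $L^\infty_\theta$. In the variable $s$ there are three cases.
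\begin{itemize}
\item If the $\phi$-factor comes from $J\phi$, put it in $L^\infty_s$ and use \eqref{gain1}.
\item If it comes from $\na^2\phi$ and the $w$-factor is $\na^2w$, there is a factor $T^iY$. Pair it with the $\phi$-factor and use \eqref{gain2}.
\item If it comes from $\na^2\phi$ and the $w$-factor is $Jw=T^kY$, pair these two, use \eqref{gain2}, and put an $\eta$-factor in $L^2_s$.
\end{itemize}

It remains to treat $\cA'[Tw](\phi,w)$, which apparently loses a derivative. We use Lemma \ref{lem:visc}(iii) and the identity $\Delta Tw=T\Delta w-\Delta'[T\eta]w$. We have
\[
\|\Delta'[T\eta]w\|_0\les N_2N_k,\qquad\|\phi_s\Delta w+w_s\Delta\phi\|_0\les K_4K_k\ka .
\]
Integration by parts gives
\[
-\iint T\Delta w\,(\phi_s\Delta w+w_s\Delta\phi)=\iint\Big(\tfrac12T\phi_s\,(\Delta w)^2+w_s\,T\Delta\phi\,\Delta w+Tw_s\,\Delta\phi\,\Delta w\Big).
\]
The first two terms are $O(K_4K_k^2\ka)$ by Lemma \ref{lem:gain}. The third, like the remainder in Lemma \ref{lem:visc}(iii), is controlled by Lemma \ref{lem:point}:
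\[
\iint|JTw||\phi|_*|w|_*\les(M_3M_{k+1}+K_4\ka N_k)N_k .
\]
Note that $\int M_3M_{k+1}\,dt\le K_4K_k$ and $\cA(w,w)\approx N_k^2$. Integrating \eqref{first}, we obtain
\begin{equation}\label{e1}
\sup N_k^2+\int M_{k+1}^2\,dt\les\cR_k .
\end{equation}

\subsubsection{Decay of the magnetic energy}
Take $\Phi=(-T^2)^k\phi$ in \eqref{local}. Then $E'[T\Phi]=-\iint\Om^2T^k(F_Y)\cdot T^k\dot Y$. Write $T^k(F_Y)=F_{YY}T^kY+R'$. Each term of $R'$ has at least two factors $T^iY$, with $1\le i\le k-1$. Hence
\[
\mathcal M=\iint\Om^2\big(\tfrac12F_{YY}T^kY+R'\big)\cdot T^kY\approx M_k^2 .
\]
Since $|\dot Y|_{k-1}\les U_k$, Lemma \ref{lem:visc}(ii) gives
\[
\dot{\mathcal M}+C^{-1}U_k^2\les N_k^2U_1^2+\|S\|_{k-1}^2+(U_kM_4+U_4M_k)M_k .
\]
Lemma \ref{lem:energy} reads $\frac d{dt}\big(E(\eta)-E(0)+\frac\iota2\|u\|^2\big)=-D$. Multiply both relations by $t$ and integrate. By \eqref{e1}, \eqref{kappa} and $\int D\,dt\le K_4^2/t_0$, we get
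\begin{equation}\label{e2}
\sup tM_k^2+\int t(U_k^2+D)\,dt\les\cR_k .
\end{equation}

\subsubsection{Decay of the velocity}
The constants in this step do not depend on $\iota\le1$. Differentiate the identity $E'[T\psi]=D-\iota\cI(\psi)$ in time, and use \eqref{global} with $\Phi=\dot\psi$. This gives
\[
\frac d{dt}\Big(\frac D2-\iota\cI(\psi)\Big)-E''[\dot\eta,T\psi]=-\iota\cI(\dot\psi)+O(VD).
\]
On the ring, $T\psi=-\dot\eta-\dot c\,Tx_2$. Differentiating $E'[Tx_2]=0$ shows that $E''[\dot\eta,Tx_2]=-E'[T\dot x_2]=O(M_1\|\Om\dot Y\|_0)$. By Lemma \ref{lem:coer}, \eqref{dots} and \eqref{I},
\begin{equation}\label{third}
\frac d{dt}\Big(\frac D2-\iota\cI(\psi)\Big)+C^{-1}\|\Om\dot Y\|_0^2\les\iota\|\dot\vr\|^2+(V+M_1^2)D .
\end{equation}

Next, the time derivative of \eqref{global} is
\begin{equation}\label{diff}
\iota\int\ddot\vr\,\Phi=\int\dot\vr\,\Delta\Phi+\int\vr\,\dot\Delta\Phi-E''[\dot\eta,T\Phi]+\iota\int(\dot\om\mathbf w+\om\dot{\mathbf w})\cdot\na\Phi .
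\end{equation}
Take $\Phi=(-\Delta_0)^{-1}\dot\vr$. The operator $\Delta-\Delta_0$ is small from $H^2$ to $L^2$, and $D$ and $V$ are small. So \eqref{dots} yields
\begin{equation}\label{fourth}
\iota\frac d{dt}\|\dot\vr\|_{\dot H^{-1}}^2+\|\dot\vr\|^2\les\|\Om\dot Y\|_0^2+VD .
\end{equation}
Add a small fixed multiple $\mu$ of \eqref{fourth} to \eqref{third}. We have $|\cI(\psi)|\les\|\dot\vr\|_{\dot H^{-1}}D^{1/2}+D^{3/2}$. If $\iota_0$ is small in terms of $\mu$, then
\[
\mathcal G=\tfrac12D-\iota\cI(\psi)+\mu\iota\|\dot\vr\|_{\dot H^{-1}}^2\approx D+\iota\|\dot\vr\|_{\dot H^{-1}}^2,\qquad
\dot{\mathcal G}+C^{-1}\big(\|\Om\dot Y\|_0^2+\|\dot\vr\|^2\big)\les(V+M_1^2)D .
\]
This fixes $\iota_0$. Multiply by $t^2$ and integrate. We have $\int t^2(V+M_1^2)D\,dt\les K_4^3$. Also $\int t\mathcal G\,dt\les\cR_4$, by \eqref{e2} and $\int t\|\dot\vr\|^2dt\le K_4^2/t_0$. Therefore
\begin{equation}\label{e3}
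\sup t^2D+\int t^2\big(\|\Om\dot Y\|_0^2+\|\dot\vr\|^2\big)\,dt\les\cR_4 .
\end{equation}

\subsubsection{Tangential derivatives of the inertial term}
Put $n=k-1\le4$ and $X=t^{-1/10}Q_k+K_4t^{-5/4}$. Lemma \ref{lem:free} and the chain rule show that, on $\{s\notin[\frac32,\frac72]\}$, the $\|\cdot\|_n$ norms of $\dot\vr$ and of $(\Delta\phi)\dot{}$ are $O(X)$.

Let $v=\zeta T^n\dot\vr$, and solve $-\Delta_0z=v$ on the annulus with Dirichlet conditions. Take $\Phi=\zeta(-T)^nz$ in \eqref{diff}. The left-hand side is $\frac\iota2\frac d{dt}\iint vz$. By Lemma \ref{lem:visc}, the first two terms on the right are
\[
-\|v\|_0^2+O\big(N_4\|v\|_0^2+X\|v\|_0\big)\qquad\text{and}\qquad O(U_2U_k\|v\|_0).
\]
The third is at most $C\|\Om\dot Y\|_n\|v\|_0$, and
\[
\|\Om\dot Y\|_n\les\|\Om\dot Y\|_0^{1/k}\,U_k^{1-1/k}\les t^{-1/10}Q_k .
\]
The fourth equals $\iota\iint(\dot\om\phi_s+\om\dot\phi_s)T\Phi$. Leaving two derivatives on $z$, we bound it by $CU_3(\|\zeta\dot\om\|_3+\|J^2\dot\phi\|_3)\|v\|_0$. We have $\Delta\dot\phi=(\Delta\phi)\dot{}-\Delta'[\dot\eta]\phi$. So Lemma \ref{lem:visc} bounds the bracket by $C(Q_4+X)$.

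Since $U_3\le t^{-1/2}$, we conclude that
\[
\iota\frac d{dt}\iint vz+\|v\|_0^2\les X^2 .
\]
Multiply by $t^{11/10}$. The derivative of the weight is absorbed because $t_0$ is large. By \eqref{kappa},
\begin{equation}\label{e4}
\int t^{11/10}\|\zeta\dot\vr\|_{k-1}^2\,dt\les\cR_k .
\end{equation}
Finally, $U_3\les\|\Delta\phi\|_3\les\|\zeta\vr\|_3+K_4/t$ and $\frac d{dt}(t\|\zeta\vr\|_3^2)\les t^{19/20}Q_4^2$. Hence
\begin{equation}\label{e5}
\sup tU_3^2\les\cR_4 .
\end{equation}

\subsubsection{Closing the bootstrap}
By \eqref{e1}, \eqref{e2}, \eqref{e3}, \eqref{e4} and \eqref{e5}, we have $K_k^2\les\cR_k$. For small $\delta_*$ the term $(K_4+\Lambda)K_k^2$ can be absorbed. Thus $K_4\les\delta$, and $K_5$ is bounded independently of $t_1$. Also $\int|\dot c|\les\int\|u\|\les\delta\Lambda$. These bounds improve \eqref{boot}.

The field $B$ is bounded. By Lemmas \ref{lem:free} and \ref{lem:point}, $\|\na_xu\|_{L^\infty}$ is integrable on bounded time intervals. So the solution and the chart are global. Since $\|u\|_{L^\infty}\les U_1+K_4/t$, the estimate \eqref{concl} follows. From now on $t_1=\infty$.

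\subsubsection{Relaxation in the infinite time limit}
We adapt Bruck's argument for gradient flows of even convex functionals \cite{Bru}. For $t\le t'$ let $z(t)=\eta(t)-\eta(t')$. By \eqref{eta} and \eqref{local},
\[
\frac12\frac d{dt}\cA_0(z,z)=\cA_0(\phi,Tz)=E'[T^2z]+\iint S\,Tz-(\cA-\cA_0)(\phi,Tz).
\]
The last two terms are $O(\ka)$. This follows from Lemma \ref{lem:visc}(i) and Lemma \ref{lem:gain}, used with both $Y(t)$ and $Y(t')$. The first term is $O(M_1(t)^2+M_1(t)M_1(t'))$. Since $t'M_1(t')^2\le1$, integration over $[\tau,t']$ gives
\[
\|J^2(\eta(\tau)-\eta(t'))\|_0^2\les\int_\tau^\infty(\ka+M_1^2)\,dt+\Big(\int_\tau^\infty M_1^2\,dt\Big)^{1/2}.
\]
The right-hand side tends to $0$ as $\tau\to\infty$. Since $N_5$ is bounded, interpolation gives convergence in $\|J^2\cdot\|_4$. Since $M_0\to0$, the limit vanishes for $2\le s\le b$. This proves Theorem \ref{thm:stab}. \qed

\section{Failure of relaxation}\label{sec:fail}
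\subsection{The displacement of a ring}
Let $|c-5|\le\frac12$ and $a_*\in[\frac52,\frac72]$. Let $W\in H^2(\Tt^2)$ minimize $\|\Delta W\|$ among functions that are odd in each variable and equal $x_2$ on the disc $\{a\le a_*\}$ around $ce_1$. Then $W$ is biharmonic outside this disc and its mirror image.

The exterior traces of $\Delta W$ and $\p_a\Delta W$ on $\{a=a_*\}$ are smooth and odd in $\theta$. We can therefore define even functions $\alpha(\theta),\beta(\theta)$ of mean zero by
\[
\alpha'=\frac{2a_*\,\p_a\Delta W}{\|\Delta W\|^2},\qquad\beta'=\frac{2a_*\,\Delta W}{\|\Delta W\|^2}.
\]
Green's formula gives, for odd $f$,
\begin{equation}\label{green}
\frac{\cA(f,W)}{\|\Delta W\|^2}=\ell(f):=\int_{\{a=a_*\}}(\alpha'f-\beta'\p_af)\,d\theta .
\end{equation}
In particular $\ell(x_2)=\ell(W)=1$.

We claim that $\beta\ne0$. Otherwise $\Delta W$ would be harmonic outside the discs with zero boundary values. It would then vanish on all of $\Tt^2$, and $W$ would be constant.

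By elliptic regularity, $\alpha$ and $\beta$ depend smoothly on $(c,a_*)$. By compactness they are uniformly bounded in every $C^n$, and $\int\beta^2d\theta\gtrsim1$.

\begin{prop}\label{prop:disp}
In the setting of Theorem \ref{thm:stab}, let $|\bar c-c(t_0)|\le\delta$. Let $\alpha,\beta$ correspond to $\bar c$ and $a_*=b+C_*\delta$. Then
\[
c_\infty-c(t_0)=\int(\beta\eta_s-\alpha\eta)(\theta,b,t_0)\,d\theta+O(\delta^2\Lambda+\delta/t_0).
\]
\end{prop}
\begin{proof}
Let $W$ correspond to $(c(t),a_*)$. By \eqref{concl}, the ring lies in the disc where $W=x_2$, so $E'[TW]=0$. Hence \eqref{global} gives
\[
\frac{\cA(\psi,W)}{\|\Delta W\|^2}=\iota\frac d{dt}\int\frac{\om W}{\|\Delta W\|^2}\,dx+O(D).
\]
The integral of the right-hand side over $[t_0,\infty)$ is $O(\delta/t_0)$. By \eqref{green}, the left-hand side equals $\ell(\phi)-\dot c$.

The curve $\{s=b\}$ lies within $O(\delta)$ of the circle $\{a=a_*\}$. Between them $\Om=0$, so $|\phi|+|\phi|_*\les\delta\ka$ there, by Lemmas \ref{lem:gain} and \ref{lem:point}. Also $|A_s-1|+|c(t)-\bar c|\les\delta$. Therefore
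\[
\ell(\phi)=\int(\alpha'\phi-\beta'\phi_s)(\theta,b,t)\,d\theta+O(\delta^2\ka)=\int(\alpha\dot\eta-\beta\dot\eta_s)(\theta,b,t)\,d\theta+O(\delta^2\ka),
\]
where the second equality uses \eqref{eta}. Integrate in time, and use \eqref{kappa} and $J\eta_\infty(\cdot,b)=0$.
\end{proof}

\subsection{Adding a weak layer}
Fix a smooth nondecreasing function $\Theta$ with $\Theta=0$ on $(-\infty,0]$, $\Theta=1$ on $[1,\infty)$, and $\Theta(y)=e^{-(\log y)^2}$ for small $y>0$. The function $g_*(\tau)=\int_0^2m(\tau\Theta^2)\,dy$ is at most $2\tau$. For large $\tau$, splitting at $\Theta=\tau^{-1/4}$ shows that $g_*(\tau)\le2\tau^{-1/2}+e^{-\frac12\sqrt{\log\tau}}$. Hence
\begin{equation}\label{gstar}
\int_0^\infty g_*(\tau)^\gamma\,\frac{d\tau}\tau<\infty .
\end{equation}
In particular $\Om_0(s)=\Theta(5(s-2))\,\Theta(5(\frac52-s))$ is a profile.

\begin{prop}\label{prop:layer}
There are $H_*,C_1>0$ with the following property. Let $(u,B)$ be a solution to which Theorem \ref{thm:stab} applies, with $\Om\ge\Om_0$ and $|c_\infty-5|<\delta_*$. Let $0<H\le\min(H_*,3-b)$, choose a sign $\pm$, and put
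\[
\vartheta(s)=\Theta(5(s-2))\,\Theta\Big(\frac{b+H-s}H\Big).
\]
Then there are arbitrarily large times $\tau$ and, for each such $\tau$ and all small $\eps>0$, solutions $(u^\eps,B^\eps)$ such that:
\begin{itemize}
\item[(i)] $(u^\eps,B^\eps)\to(u,B)$ in $C^\infty(\Tt^2\times[0,\tau])$ as $\eps\to0$, and $u^\eps(0)=u(0)$ if $\iota>0$;
\item[(ii)] Theorem \ref{thm:stab} applies to $(u^\eps,B^\eps)$ at time $\tau$, with the profile $\Om+\eps\vartheta$ and with $\delta=C_1H^{(1-\gamma)/2}$;
\item[(iii)] $c^\eps(\tau)\to c(\tau)$ as $\eps\to0$, and $\pm(c^\eps_\infty-c^\eps(\tau))\approx H^{1-\gamma/2}$.
\end{itemize}
The constants do not depend on $(u,B)$ or $\Om$.
\end{prop}
\begin{proof}
\emph{Step 1: a new chart for the old solution.} Outside the ring the labels can be chosen freely. Fix $P\in C_c^\infty(-\frac12,\frac12)$ with $P(0)=0$ and $P'(0)=1$. Let $\beta$ correspond to $\bar c=c_\infty$ and $a_*=b+H+C_*\delta$. Set
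\[
\eta^\sharp(\theta,s)=\pm H^{2-\gamma/2}\,P\Big(\frac{s-b-H}H\Big)\beta(\theta).
\]
The bounds on $\beta$ are uniform, so we can fix $C_1$ such that $\|J^2\eta^\sharp\|_4\le\delta/4$.

Let $\xi(s)$ be a standard cutoff, equal to $1$ within distance $d/2$ of $[2,b]$ and to $0$ beyond distance $d$. Since $\eta_\infty$ vanishes on $[2,b]$, Poincar\'e's inequality bounds $\|J^2(\xi\eta_\infty)\|_4$ by $C$ times the corresponding norm of $\eta_\infty$ on the $d$-neighborhood of $[2,b]$. This tends to $0$ with $d$. Fix $d<H/2$ such that $\|J^2(\xi\eta(\tau))\|_4\le\delta/4$ for all large $\tau$. Then
\[
\hat\eta=\xi\eta(\tau)+\eta^\sharp
\]
satisfies $\|J^2\hat\eta\|_4\le\delta/2$, and $(\Om,c(\tau),\hat\eta)$ still represents $B(\tau)$. We use hats for quantities computed in this chart.

By \eqref{concl}, there is a sequence $\tau\to\infty$ along which $\tau Q_4(\tau)\to0$. We claim that $\tau\hat Q_4(\tau)\to0$ as well. Where $\xi=1$, and off the annulus, the two charts and their time derivatives agree. On the rest of the annulus $\Om=0$, and Lemma \ref{lem:free} applies with $d_0\approx d$, because $\|u\|_{L^\infty}\to0$. There it gives $\tilde\psi=o(1/\tau)$ and $\p_t\tilde\psi=O(\tau^{-5/4})$ in every $C^n$. This takes care of $\hat U_4$ and of the term with weight $\tau^{1/10}$. In the same region, in either chart, $\dot\vr=A_s\Delta\p_t\tilde\psi+O(\tau^{-2})$. So $\|\dot{\hat\vr}\|\les\|\dot\vr\|+O(\tau^{-2})=o(\tau^{-3/2})$, and the claim follows.

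Along the same sequence,
\[
\sup_{[\tau-1,\tau]}\|\om\|\les\|\om(\tau)\|+\int_{\tau-1}^\tau\|\dot\vr\|\,dt=o(1/\tau).
\]
Fix a large $\tau$ in the sequence such that \eqref{hyp} holds strictly for the new chart, and
\[
|c(\tau)-c_\infty|<\delta,\qquad|c(\tau)-5|<\delta_*,\qquad\Lambda_\Om(\tau)\le H^\gamma,\qquad1/\tau\le H .
\]

\emph{Step 2: the perturbed solution.} Transport the label $\hat s$ back to time $0$ by the flow of $u$, and call the result $s^0$. Let $(u^\eps,B^\eps)$ be the symmetric solution with
\[
B^\eps(0)=B(0)+\eps\vartheta(s^0)\na_x^\perp s^0=(\Om+\eps\vartheta)(s^0)\na_x^\perp s^0\quad\text{in }\cD,
\]
and with $u^\eps(0)=u(0)$ if $\iota>0$. The added field is $\eps$ times a fixed smooth field, so continuous dependence gives (i).

Transport $s^0$ by $u^\eps$ to time $\tau$. The result $s^\eps$ tends to $\hat s$ locally in $C^\infty$, and $B^\eps(\tau)=(\Om+\eps\vartheta)(s^\eps)\na_x^\perp s^\eps$. The level curves of $s^\eps$ enclose the same areas as those of $\hat s$, which is the first condition in \eqref{gauge}. The derivative in $c$ of the second integral in \eqref{gauge} is close to $-\pi\sqrt{9/2}$. So the implicit function theorem gives a center $c^\eps(\tau)\to c(\tau)$ for which that integral vanishes. Let $a=s+\tilde\eta^\eps$ describe the level curves around this center. Then $\eta^\eps=\hat\eta+\zeta(\tilde\eta^\eps-\hat\eta)$ gives a chart representing $B^\eps(\tau)$, and $\eta^\eps\to\hat\eta$ in $C^\infty$. Since $\tau$ is fixed, \eqref{hyp} and the bounds on $c$ persist for small $\eps$.

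\emph{Step 3: the new profile.} Where $\Om\ge\eps\vartheta$, we have $m(t(\Om+\eps\vartheta)^2)\le4m(t\Om^2)$. Elsewhere this quantity is at most $4m(t\eps^2\vartheta^2)$. Since $\Om\ge\Om_0$, for small $\eps$ the second case occurs only when $|s-b|\le H$. Hence
\[
g_{\Om+\eps\vartheta}(t)\le4g_\Om(t)+4Hg_*(\eps^2t).
\]
By \eqref{gstar}, $\Lambda_{\Om+\eps\vartheta}(\tau)\les H^\gamma$, uniformly in $\eps$. The other conditions in Definition \ref{def:profile} clearly hold for small $\eps$, with $b+H$ in place of $b$. This proves (ii) if $H_*$ is small.

\emph{Step 4: the displacement.} At $s=b+H$ we have $\hat\eta=0$ and $\hat\eta_s=\pm H^{1-\gamma/2}\beta$. Moreover $\delta^2H^\gamma+\delta/\tau\les H$. For small $\eps$, Proposition \ref{prop:disp} gives
\[
c_\infty^\eps-c^\eps(\tau)=\pm H^{1-\gamma/2}\int\beta^2\,d\theta+O(H).
\]
This proves (iii) if $H_*$ is small.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
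Let $r=\delta_*/2$, and define $H_n$ by $H_n^{1-\gamma/2}=1/(n+n_0)$ for $n\ge1$. For large $n_0$ we have $H_n\le H_*$ and
\[
\sum_nH_n<\tfrac12,\qquad\sum_nH_n^{1-\gamma/2}=\infty .
\]
Start from the steady solution $(u^0,B^0)=(0,B_{\Om_0,5})$, to which Theorem \ref{thm:stab} applies at any large time. Given $(u^{n-1},B^{n-1})$, apply Proposition \ref{prop:layer} with $H=H_n$. This gives a global solution $(u^n,B^n)$ with profile $\Om_n$, starting time $\tau_n$, size $\delta_n$ and center $c_n(t)$.

We first take $\tau_n\ge\tau_{n-1}+1$ large and then $\eps$ small, so that
\begin{equation}\label{close}
\|(u^n,B^n)-(u^{n-1},B^{n-1})\|_{C^{n+n_0}(\Tt^2\times[0,\tau_n])}+\|\Om_n-\Om_{n-1}\|_{C^n}\le2^{-n-n_0}
\end{equation}
and $|c_n(\tau_n)-c_{n-1}(\infty)|\le H_n$. For large $n_0$, the increment $c_n(\infty)-c_{n-1}(\infty)$ then has the chosen sign, and its size is comparable to $1/(n+n_0)$.

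Choose the sign $+$ until $c_n(\infty)>5+r$, then the sign $-$ until $c_n(\infty)<5-r$, and so on. Each phase ends, because the harmonic series diverges. For large $n_0$ we always have $|c_n(\infty)-5|<\delta_*$, so the induction continues. The lower and upper limits of $c_n(\infty)$ are $5-r$ and $5+r$.

By \eqref{close}, $(u^n,B^n)$ converges in $C^\infty$, on bounded time intervals, to a global smooth solution $(u,B)$. Likewise $\Om_n$ converges in $C^\infty$ to some $\Om_*\ge\Om_0$ supported in $[2,3]$. Let $c$ be piecewise linear with $c(0)=5$ and $c(\tau_n)=c_n(\tau_n)$. For $\tau_n\le t\le\tau_{n+1}$, \eqref{close} and \eqref{concl} give
\[
\|u(t)\|_{H^1}+\|B(t)-B_{\Om_*,c(t)}\|_{L^\infty}\les2^{-n}+\delta_n\longrightarrow0 .
\]
So every $B_{\Om_*,c}$ with $|c-5|\le r$ is a limit point of $B(t)$. The fields with $c=5$ and $c=5-r$ are not translates of each other, because the distances between their rings differ. Hence $B(t)$ does not converge, even in distributions and up to translations.

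Finally, $u(0)=0$ if $\iota>0$, and $B(0)$ lies within distance $1$ of $B_{\Om_0,5}$ in $C^{n_0}$. Undo the scaling of Section \ref{sec:rings}. For the MHD system we take $\lambda=\nu\iota$, with $\iota>0$ as small as we like. For the Stokes law any $\lambda>0$ is allowed. In both cases $B(0)$ is multiplied by the arbitrarily small factor $\sqrt{\nu\lambda}$. \qed

\end{document}
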